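\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\fo}{\mathfrak{o}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\HH}{\mathsf{H}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\area}{\operatorname{area}}
\newcommand{\lz}[1]{\left\langle #1\right\rangle}

\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}

\title[The rank of reflective hyperbolic lattices]{The rank of reflective hyperbolic lattices over $\Z[\sqrt2]$ and other totally real rings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A reflective hyperbolic lattice over the integers of a totally real field other than $\Q$ has rank at most $9$. This is sharp, so compact arithmetic hyperbolic Coxeter polytopes exist exactly up to dimension $8$. The best previous bound on the dimension was $15$. Over $\Z[\sqrt2]$ the rank is at most $8$. We obtain a finite list of candidates by comparing the isoperimetric inequality for the Weyl chamber with Siegel's formula. We then eliminate the candidates by hand, mostly by reducing their roots modulo $\sqrt5$.
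\end{abstract}

\maketitle

\section{Introduction and statement of the main theorems}

The isometries of a lattice of signature $(n,1)$ act on hyperbolic space $\Lambda^n$. Let $F\subset\R$ be a totally real number field with ring of integers $\fo$. An $\fo$-lattice of signature $(n,1)$ is \emph{arithmetic} if its form is positive definite at every other embedding of $F$. Its isometry group is then discrete and of finite covolume. The lattice is \emph{reflective} if the reflections in this group generate a subgroup of finite index.

Mark \cite{Mark} took up the classification of reflective lattices over $\Z[\sqrt2]$, and listed 432 strongly squarefree ones of rank $3$. To carry that classification to higher rank or to other fields, one needs to know where it stops. We prove the following, with no hypothesis on the determinant, the degree or the class number.

\begin{theorem}\label{main}
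Let $F\neq\Q$ be a totally real field. Every reflective arithmetic hyperbolic lattice over the integers of $F$ has rank at most $9$.
\end{theorem}

\begin{theorem}\label{root2}
Every reflective arithmetic hyperbolic lattice over $\Z[\sqrt2]$ has rank at most $8$.
\end{theorem}

Bugaenko \cite{Bu84,Bu92} found reflective lattices over $\Q(\sqrt5)$ of every rank from $3$ to $9$, so Theorem \ref{main} is sharp. By Vinberg \cite{Vi67}, an arithmetic reflection group has finite index in the isometry group of an arithmetic lattice (see also \cite[Section 2]{Be16}). When $F=\Q$ and $n\geq4$, the form is isotropic and the group is not cocompact. We therefore have the following.

\begin{corollary}
For $n\geq 2$, there is a cocompact arithmetic reflection group in $\Lambda^n$ if and only if $n\leq8$.
\end{corollary}

Over $\Z[\sqrt2]$, Bugaenko's examples \cite{Bu90} reach rank $7$. We do not decide whether rank $8$ occurs for this ring, and we do not enumerate the lattices of smaller rank.

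As in \cite{Al12} and \cite{Mark}, the proof first produces a finite list and then decides reflectivity for its members. The first step compares the volume of the mirrors with the volume of the whole quotient. A comparison of this kind is known in the theory of reflective modular forms; see Ma \cite{Ma}. In the second step we embed a well chosen root lattice and study its orthogonal complement. Esselmann \cite{Es} also used root sublattices to obstruct reflectivity over $\Z$. Our inequality for polygons is a variant of the thin part estimates of Nikulin \cite{Ni00} and Allcock \cite{Al12}. The main new ingredient is that, over $\Q(\sqrt5)$, several orthogonal root systems of type $I_2(5)$ impose congruences modulo $5$ on the remaining mirrors.

In rank $3$, the reflective lattices over $\Z$ were classified in \cite{Ni00} and \cite{Al12}. Mcleod \cite{Mc} recently found two classes missing from Mark's list, and treated $\Q(\sqrt5)$ and $\Q(\sqrt{13})$. For $\Q(\sqrt3)$ see \cite{R3}. In high rank, Vinberg \cite{Vi84} showed that $n\leq29$ for every field, and Esselmann \cite{Es} proved the sharp bound $n\leq21$ for $F=\Q$. For cocompact arithmetic groups, the best bound we know of is Kolpakov's $n\leq15$ \cite{Ko}. Belolipetsky \cite{Be11} proved $n\leq12$ when the reflection group is itself a congruence subgroup.

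Section \ref{background} contains what we need about lattices and right-angled polytopes. In Section \ref{finite} we show that rank $10$ or more forces $F=\Q(\sqrt5)$, and we describe the candidates of ranks $10$ and $11$. In Section \ref{decide} we show that none of them is reflective, and finish the proofs of both theorems.

\section{Background}\label{background}

Throughout, $F$ has degree $g\geq2$ and discriminant $d$. We write $\varphi=(1+\sqrt5)/2$. Our reference for quadratic forms is \cite{OM}.

\subsection{Lattices and roots}
Let $(V,Q)$ be a quadratic space over $F$ of dimension $N=n+1$, of signature $(n,1)$ and positive definite at the other embeddings. We call $Q(x)$ the norm of $x$, and put $x\cdot y=Q(x+y)-Q(x)-Q(y)$. A lattice $L$ in $V$ is \emph{integral} if $Q(L)\subset\fo$. Determinants, duals and unimodularity refer to $x\cdot y$. We write $\lz{c_1,\dots,c_k}$ for the form $\sum c_ix_i^2$, $\HH$ for the form $x_1x_2$, and $M(c)$ for $M$ with its form multiplied by $c$. The root lattices $A_1,A_2,H_3,H_4$ are scaled so that their roots have norm $1$.

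A \emph{root} of $L$ is a vector $r$ of positive norm whose reflection $x\mapsto x-(x\cdot r)r/Q(r)$ preserves $L$. When $\fo$ is a PID we take $r$ primitive in $L$. The mirrors $r^\perp$ cut $\Lambda^n$ into chambers, each a fundamental domain for the group $W$ generated by the reflections. The group $\Aut(L)$ of isometries preserving the future cone is cocompact, since $F\neq\Q$. So $L$ is reflective if and only if its chambers are compact. Reflections whose mirrors have a common point generate a finite group.

\subsection{Reduced lattices}
We use a version of the strongly squarefree condition that treats dyadic primes like the others. It goes back to Watson's reduction and to Bruhat and Tits \cite{BT}.

Call a quadratic space over a finite field \emph{nonsingular} if no nonzero vector of norm $0$ is orthogonal to the whole space. The bilinear form is then nondegenerate, except in odd dimension and characteristic $2$, where its kernel is a line. Let $L$ be integral, and let $\fp$ be a prime with uniformizer $\varpi$, residue field of order $q$, and $e=\ord_\fp2$. Put
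$$L_\fp^\circ=\{x\in L_\fp: Q(x)\in\fp,\ x\cdot L_\fp\subset\fp\}.$$
Then $Q$ is nonsingular on $L_\fp/L_\fp^\circ$. We say that $L$ is \emph{reduced} if, for every $\fp$, the form $Q/\varpi$ is nonsingular on $L_\fp^\circ/\varpi L_\fp$. Let $a_\fp$ be the dimension of the latter space. The prime $\fp$ is \emph{bad} if $a_\fp>0$.

\begin{lemma}\label{reduce}
The isometry group of any lattice preserves a reduced lattice. If the first lattice is reflective, so is the second.
\end{lemma}
\begin{proof}
Let $L$ be maximal among the integral lattices preserved by the group. The lattice $R=\{x\in L_\fp^\circ:Q(x)\in\fp^2,\ x\cdot L_\fp^\circ\subset\fp^2\}$ contains $\varpi L_\fp$, and $\varpi^{-1}R$ is integral and invariant. So $R=\varpi L_\fp$, which says that $L$ is reduced. Every mirror of the first lattice is a mirror of $L$.
\end{proof}

From now on $L$ is reduced. Passing from $(L_\fp,Q)$ to $(L_\fp^\circ,Q/\varpi)$ is a duality that preserves isometry groups and replaces $a_\fp$ by $N-a_\fp$. If $F$ has narrow class number $1$, as $\Q(\sqrt2)$ and $\Q(\sqrt5)$ do, we can perform it globally with a totally positive generator of $\fp$. We may then assume $a_\fp\leq N/2$ for all $\fp$, and we call such a lattice \emph{normalized}.

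Write $a=a_\fp$ and $\nu=\ord_\fp\det L$. Lifting nondegenerate subspaces of the two quotients gives
\begin{equation}\label{jordan}
L_\fp=E\perp E'(\varpi)\perp D,
\end{equation}
with $E$ and $E'$ unimodular, and determined by their reductions. There are three cases.
\begin{itemize}
\item If $\fp$ is odd, or $N$ and $a$ are even, then $D=0$ and $\nu=a$.
\item If $\fp$ is dyadic and $N$ is odd, then $D=\lz c$ with $\ord_\fp c\in\{0,1\}$ of the same parity as $a$, and $\nu=a+e$.
\item If $\fp$ is dyadic, $N$ is even and $a$ is odd, then $D$ has rank $2$, $D\cdot D\subset\fp$, and $\nu\geq a+1$.
\end{itemize}
In particular, if $N$ and $a$ are even, then adjoining a square root of $(-1)^{N/2}\det L$ to $F_\fp$ causes no ramification.

\begin{lemma}\label{roots}
The reflection in a primitive vector $r\in L_\fp$ preserves $L_\fp$ if and only if either $Q(r)$ is a unit, or $r\in L_\fp^\circ$ and $Q(r)/\varpi$ is a unit.
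\end{lemma}
\begin{proof}
The condition is $r\cdot L_\fp\subset Q(r)\fo_\fp$, and it holds in both cases. Conversely, if it holds and $r\notin L_\fp^\circ$, then $Q(r)$ must be a unit. If $r\in L_\fp^\circ$, apply the same argument to $(L_\fp^\circ,Q/\varpi)$.
\end{proof}

We call $r$ \emph{short} at $\fp$ in the first case and \emph{long} at $\fp$ in the second.

\subsection{Embedding sublattices}

\begin{lemma}\label{embed}
Suppose $F$ has narrow class number $1$ and $L$ is normalized of rank $N\geq9$. Let $K$ be a totally positive definite integral lattice of rank $k<N$.
\begin{enumerate}[(i)]
\item The genus of $L$ has one class.
\item Suppose an embedding $K_\fp\to L_\fp$ is given for every $\fp$. Then there is an embedding $K\to L$ that agrees with the given one, up to an isometry of $L_\fp$, at any finitely many prescribed primes.
\item $K_\fp$ embeds in $L_\fp$ if it is unimodular and $k<N-a_\fp$. It also embeds if $\fp$ is odd, $\ord_\fp\det K=1$ and $k+1<N-a_\fp$.
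\end{enumerate}
\end{lemma}
\begin{proof}
(i) Each $L_\fp$ has a summand $\HH$, so all units are spinor norms. Hence the genus is one spinor genus, and this is one class because $V$ is indefinite \cite[102:7, 104:5]{OM}.

(ii) Embed $K$ in $V$ by the Hasse--Minkowski theorem. At the prescribed primes, and at the finitely many primes where $K_\fp\not\subset L_\fp$, use Witt's theorem to move $L_\fp$ so that it contains $K_\fp$ in the given way. Then apply (i).

(iii) A nonsingular space over a finite field contains every nondegenerate space of smaller dimension, and Hensel's lemma lifts the embedding. In the second case $K_\fp$ lies in a unimodular lattice of rank $k+1$, since $\HH$ represents everything.
\end{proof}

\subsection{Right-angled polytopes}
A compact right-angled hyperbolic polytope is simple, and its faces are right-angled. Consider a compact right-angled polygon with outward unit normals $n_k$ and side lengths $\ell_k$, in cyclic order. Let $p$ be the unit time-like vector at the vertex between sides $k$ and $k+1$. Then
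\begin{equation}\label{normals}
n_{k-1}=p\sinh\ell_k-n_{k+1}\cosh\ell_k,\qquad
n_{k+2}=p\sinh\ell_{k+1}-n_k\cosh\ell_{k+1}.
\end{equation}
So the Lorentzian product of $n_{k-1}$ with $n_{k+1}$ is $-\cosh\ell_k$, and with $n_{k+2}$ it is $-\sinh\ell_k\sinh\ell_{k+1}$.

\begin{lemma}\label{thin}
\begin{enumerate}[(i)]
\item A compact right-angled polygon has two adjacent sides whose lengths satisfy $(2\cosh\ell-2)(2\cosh\ell'-2)<16$.
\item A compact right-angled polytope of dimension at least $3$ has a pentagonal $2$-face. This pentagon has a side with $\cosh\ell\leq\varphi$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) Fix an interior point. Let $h_k$ be the hyperbolic sine of its distance to the line of side $k$, and put $s_k=\sinh(\ell_k/2)$. Choose $k$ to maximize $h_k\sqrt{s_k}$. By symmetry we may assume $h_{k+1}\geq h_{k-1}$. Pairing \eqref{normals} with the interior point gives
$$(1+\cosh\ell_k)h_{k+1}\geq h_{k-1}+h_{k+1}\cosh\ell_k=\sqrt{1+h_k^2+h_{k+1}^2}\,\sinh\ell_k .$$
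Hence $h_{k+1}^2\coth^2(\ell_k/2)>h_k^2+h_{k+1}^2$, that is, $h_{k+1}>h_ks_k$. The choice of $k$ now gives $s_ks_{k+1}<1$, which is the assertion.

(ii) A $3$-face is simple and has no triangles or quadrilaterals, so it has a pentagon by Euler's formula. In a right-angled pentagon $\cosh\ell_k=\sinh\ell_{k+2}\sinh\ell_{k+3}$, by \eqref{normals}. So the shortest side has $\cosh\ell\geq\cosh^2\ell-1$.
\end{proof}

\section{Reducing to a finite list}\label{finite}

\subsection{The density of mirrors}
At each place of $F$, let $\mu$ be the measure $|\det|^{1/2}\,dx_1\cdots dx_N/dQ$ on a quadric $Q=m$. Here $\det$ is the Gram determinant of the coordinate basis, and we use Lebesgue measure on $\R$ and give $\fo_\fp$ volume $1$. For an integral $\fo_\fp$-lattice $M$, let $\delta(M)$ be the maximum over units $u$ of the measure of $\{x\in M:Q(x)=u\}$. Put
$$\beta_\fp=\delta(L_\fp)+\delta\bigl(L_\fp^\circ(\varpi^{-1})\bigr),\qquad
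c_N=\frac{(2\pi)^{N/2}}{\Gamma(N/2)},\qquad
t_N=(N-2)\int_0^\pi\sin^{N-2}\theta\,d\theta.$$
The sequence $t_N$ is increasing, with $t_9=6.4$, $t_{10}=35\pi/16>6.872$ and $t_{11}=256/35>7.314$.

Let $s$ be the number of totally positive square classes of $F$ with even valuation at every prime. Then $s\leq2^{g-1}h$, where $h$ is the class number, and $s=1$ if the narrow class number is $1$.

We use Siegel's theorem in the following form. Let $N\geq5$, let $G=\operatorname{Spin}(V\otimes_\Q\R)$, and let $G_M$ be the arithmetic subgroup preserving a lattice $M$. Let $m$ be totally positive, and let $f$ be bounded, measurable and compactly supported on the quadric $Q=m$ in $V\otimes_\Q\R$. Then the mean over $\gamma\in G_M\backslash G$ of $\sum_{x\in M,\,Q(x)=m}f(\gamma^{-1}x)$ equals
\begin{equation}\label{siegel}
d^{-n/2}\int f\,d\mu\ \prod_\fp\mu\{x\in M_\fp:Q(x)=m\}.
\end{equation}
See \cite{Si,We,BR}. This is the adelic mean value formula for the quadric. There is no sum over a genus, because the spin group satisfies strong approximation, and both it and the stabilizer of a vector have Tamagawa number $1$.

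\begin{lemma}[Mirror inequality]\label{mirror}
If $L$ is reduced and reflective and $N\geq5$, then
\begin{equation}\label{key}
t_N<s\,c_N^{\,g}\,d^{-(N-1)/2}\prod_\fp\beta_\fp.
\end{equation}
\end{lemma}
\begin{proof}
Let $P$ be a chamber. The distance $\rho$ from an interior point has Laplacian $(n-1)\coth\rho>n-1$. So the divergence theorem gives
\begin{equation}\label{iso}
\area(\partial P)>(n-1)\vol(P).
\end{equation}

Let $m$ run over representatives of the totally positive square classes. Define $M=M_m$ by $M_\fp=\varpi^jL_\fp$ if $\ord_\fp m=2j$, and $M_\fp=\varpi^jL_\fp^\circ$ if $\ord_\fp m=2j+1$. By Lemma \ref{roots}, the mirrors are exactly the hyperplanes $x^\perp$ with $x\in M_m$ and $Q(x)=m$. Each mirror comes from one $m$ and two vectors $\pm x$.

Fix a ball $\Omega\subset\Lambda^n$ and put $f(x)=\area(x^\perp\cap\Omega)$. The sum of \eqref{siegel} over $m$ is twice the mean area of the mirrors inside a random translate of $\Omega$. We may compute this mean using the commensurable group $W$. The sum is therefore $\vol(\Omega)\area(\partial P)/\vol(P)$.

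Let $\omega_k$ be the volume of the unit $k$-sphere. At a definite place the quadric has mass $c_N|m|^{N/2-1}$. At the indefinite place, $\mu$ is $c_N|m|^{N/2-1}/\omega_n$ times the standard measure on unit space-like vectors. By Crofton's formula, $f$ has integral $\omega_{n-1}\vol(\Omega)$ for that standard measure. The factor at $\fp$ is at most $|m|_\fp^{N/2-1}$ times the first or second term of $\beta_\fp$, according to the parity of $\ord_\fp m$.

The powers of $m$ cancel by the product formula, and each pattern of parities belongs to at most $s$ square classes. Hence
$$\frac{\area(\partial P)}{\vol(P)}\leq\frac{\omega_{n-1}}{\omega_n}\,s\,c_N^{\,g}\,d^{-n/2}\prod_\fp\beta_\fp.$$
Since $t_N=(n-1)\omega_n/\omega_{n-1}$, the lemma follows from \eqref{iso}.
\end{proof}

\subsection{Local factors}
Put $\sigma_0=0$, and for $j\geq1$ put
$$\sigma_j=\begin{cases}1+(2q^e-1)q^{1-j}&\text{if $\fp$ is dyadic and $j$ is odd,}\\
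1+q^{-\lfloor j/2\rfloor}&\text{otherwise.}\end{cases}$$

\begin{lemma}\label{local}
With $a=a_\fp$ and $\nu=\ord_\fp\det L$, we have
\begin{equation}\label{beta}
\beta_\fp\leq q^{-\nu/2}\bigl(\sigma_{N-a}+q^{a-N/2}\sigma_a\bigr).
\end{equation}
If $N\geq10$, then $\beta_\fp\leq(1+q^{-5})\max(1,q^{e-2})$.
\end{lemma}
\begin{proof}
The determinant of $L_\fp^\circ(\varpi^{-1})$ has valuation $\nu+N-2a$. So by duality, \eqref{beta} follows once we show $\delta(L_\fp)\leq q^{-\nu/2}\sigma_j$ for $j=N-a$.

Give $L_\fp$ volume $1$, and consider the density of the values of $Q$ at a unit $u$. Each smooth solution of $Q=u$ in $L_\fp/L_\fp^\circ$ contributes $q^{1-j}$. If $\fp$ is odd or $j$ is even, all solutions are smooth, and there are at most $q^{j-1}\sigma_j$ of them. Otherwise there are $q^{j-1}$ solutions, and exactly one is singular. Its coset has volume $q^{-j}$ and is stable under multiplication by $1+\fp$. So its contribution to the density is constant on $u(1+\fp)^2$, a set of volume $1/(2q^{e+1})$. That contribution is thus at most $2q^{e+1-j}$, which proves \eqref{beta}.

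For the second assertion we may assume $a\leq N/2$. The case $a=0$ is immediate from \eqref{beta} and the value of $\nu$. Let $a\geq1$. For odd $\fp$ we get $\beta_\fp\leq q^{-1/2}(1+q^{-2})+2q^{-5/2}<1$. For dyadic $\fp$ we have $\nu\geq2$ and $\nu+N-2a\geq6$, and also $\nu\geq a+1$ if $a$ or $N-a$ is odd. So the two terms of \eqref{beta} are at most
$$\max\bigl(\tfrac9{16},\tfrac12+2q^{e-7}\bigr)\quad\text{and}\quad\max\bigl(\tfrac3{16},\tfrac18+2q^{e-5}\bigr).$$
Their sum is at most $\frac{15}{16}\max(1,q^{e-2})$.
\end{proof}

\subsection{The ground field}

\begin{lemma}\label{field}
If $L$ is reflective of rank $N\geq10$, then $F=\Q(\sqrt5)$.
\end{lemma}
\begin{proof}
Since $\prod_{\fp\mid2}q^e=2^g$, Lemma \ref{local} gives $\prod\beta_\fp\leq2^{g-2}\zeta(5)^g$. The factor $2^{g-2}$ can be dropped if $e\leq2$ at every prime. We have $c_{10}<409$ and $c_{N+1}/c_N<1.15<d^{1/2g}$ for $N\geq10$. So \eqref{key} implies
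\begin{equation}\label{crude}
6.8<2^{2g-3}h\,\zeta(5)^g\,409^g\,d^{-9/2}.
\end{equation}
Every ideal class contains an ideal of norm at most $\sqrt d\,g!/g^g$, so $h\leq d\,(g!/g^g)^2\zeta(2)^g$. By Stirling's formula,
$$2^{2g-3}\bigl(\zeta(2)\zeta(5)\bigr)^g(g!/g^g)^2<\tfrac\pi4\exp(\tfrac1{12})\,g\,(0.924)^g<4.$$
Hence $d^{1/g}<409^{2/7}<5.6$.

The totally real fields with $d^{1/g}<5.6$ are the quadratic fields with $d\leq29$, the cubic fields with $d=49,81,148,169$, and the quartic field with $d=725$ \cite{Vo}. All have $h=1$. The right side of \eqref{crude} is then less than $5.1$ unless $d=5,8$ or $49$. For $d=49$ we have $s=1$ and $2$ is unramified, so the right side of \eqref{key} is less than $2$.

Let $d=8$. For $N\geq11$ the right side of \eqref{key} is at most $c_{11}^2\,8^{-5}\zeta(5)^2<7.23<t_{11}$. For $N=10$ we have $c_{10}^2\,8^{-9/2}<14.38$, so \eqref{key} requires $\prod\beta_\fp>0.47$. A bad odd prime has $q\geq7$ and $\beta_\fp<0.38$, so there is none.

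Thus $\Delta=-\det L$ is a unit times a power of $\sqrt2$. It has negative field norm, and it is a square modulo $4$, as is the signed determinant of any integral lattice of even rank. The squares modulo $4$ are $0,1,2,3+2\sqrt2$. If $4\nmid\Delta$, then $\Delta$ or $\Delta/2$ is a unit congruent to $1$ modulo $2$, and such a unit has field norm $+1$. Therefore $\nu\geq4$ at $(\sqrt2)$, and \eqref{beta} gives $\beta_{(\sqrt2)}<0.45$. The odd primes contribute less than $1.01$, a contradiction.
\end{proof}

\subsection{The remaining lattices}

\begin{lemma}\label{list}
Let $L$ be normalized and reflective over $\Z[\varphi]$, of rank $N=10$ or $11$. Put $\fq=(\sqrt5)$ and $a=a_\fq$. Then $N-a_\fp\geq7$ for all $\fp$, and one of the following holds.
\begin{enumerate}[(A)]
\item $(N,a)=(10,0)$ or $(11,1)$.
\item $N=10$ and $a\in\{1,2\}$. There is exactly one other bad prime $\fp_0$. It is not $(3)$, it has $a_{\fp_0}=1$, and if $a=2$ it has norm $11$.
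\item $(N,a)=(11,0)$. We have $a_\fp\leq1$ for odd $\fp$, and $a_{(2)}\leq2$. If $a_{(2)}=2$, no other prime is bad.
\end{enumerate}
\end{lemma}
\begin{proof}
Table \ref{tab} lists the bounds \eqref{beta}. The product of $1+q^{-5}$ over all primes is less than $1.002$.

\begin{table}[ht]
\begin{tabular}{l|ccccc}
 & $a_\fp=1$ & $2$ & $3$ & $4$ & $5$\\ \hline
$q=4$, $N=10$ & .258 & .256 & .069 & .081 & .033\\
$q=4$, $N=11$ & .255 & .127 & .066 & .036 & .024\\
$q=5$ & .450 & .203 & .095 & .049 & .038\\
$q=9$ & .334 & .112 & .038 & .014 & .009\\
$q=11$ & .302 & .092 & .028 & .010 & .006\\
$q\geq19$ & .230 & .053 & .013 & .003 & .002
\end{tabular}
\caption{Upper bounds for $\beta_\fp$ over $\Z[\varphi]$ in ranks $10$ and $11$}\label{tab}
\end{table}

Let $N=10$. Since $c_{10}^2\,5^{-9/2}<119.13$, the product of $\beta_\fp$ over the bad primes exceeds $0.0575$. The Hilbert symbol $(-1,-\det L)$ is nontrivial at exactly one real place, so it is nontrivial at some prime $\fp_0$. Then $a_{\fp_0}$ is odd, and $\fp_0$ is $(2)$ or has $q\equiv3\pmod4$. So $\beta_{\fp_0}\leq0.302$ and $a_{\fp_0}\leq3$.

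The product over the other bad primes exceeds $0.19$. Hence there is at most one of them, and it has $a_\fp\leq2$. If $a=1$ then $\beta_{\fp_0}>0.127$, and if $a=2$ then $\beta_{\fp_0}>0.283$. The table now gives (A) or (B).

Let $N=11$. Since $c_{11}^2\,5^{-5}<70.38$, the product of $\beta_\fp$ over $(2)$ and the bad odd primes exceeds $0.103$. Here $\beta_{(2)}<0.501$ even when $a_{(2)}=0$. As $0.501\cdot0.203<0.102$, the table gives (A) or (C).
\end{proof}

\begin{lemma}\label{list2}
A normalized reflective lattice of rank $9$ over $\Z[\sqrt2]$ has no bad odd prime.
\end{lemma}
\begin{proof}
At $\fp=(\sqrt2)$, formula \eqref{beta} gives $\beta_\fp<0.52$ unless $a_\fp=1$. In that case $L_\fp^\circ(\varpi^{-1})=\lz u\perp E(\varpi)$, with $u$ a unit and $E$ unimodular of rank $8$. We can then improve on $\sigma_1$. A vector $(x,y)$ of unit norm has $x$ a unit. The vectors with $y\notin\varpi E$ are smooth in $y$, and contribute at most $1+2^{-4}$ to the density. The others form a set of volume $2^{-9}$, and contribute at most $2^{-5}$ by the argument of Lemma \ref{local}. Replacing $\sigma_1$ by $1.1$ gives $\beta_\fp<0.42$.

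A bad odd prime has $\beta_\fp<0.38$, and the other odd primes contribute less than $1.002$. Since $c_9^2\,8^{-4}<27.55$, a bad odd prime would make the right side of \eqref{key} less than $5.5<t_9$.
\end{proof}

\section{Ruling out reflectivity}\label{decide}

Until Section \ref{last} we have $\fo=\Z[\varphi]$, $\fq=(\sqrt5)$, $\varpi=2+\varphi=\varphi\sqrt5$ and $a=a_\fq$, and $L$ is normalized. The words short and long refer to $\fq$, and a bar denotes Galois conjugation. In $\fo/\fq=\F_5$ we have $\varphi=3$, and the nonzero squares are $\pm1$.

We write $L_\fq=E\perp E'(\varpi)$ as in \eqref{jordan}. A unimodular $\fo_\fq$-lattice $\lz{c_1,\dots,c_k}$ is determined by its rank and its \emph{discriminant}, the class of $\prod c_i$ modulo squares. The discriminants of $\HH$, $A_1$ and $H_4$ are squares, and that of $A_2$ is not.

Let $I$ be the root lattice of type $I_2(5)$, with basis $\alpha_1,\alpha_2$ of norm $1$ and $\alpha_1\cdot\alpha_2=-\varphi$. Then $I^*/I\cong\F_5$. Also $I_\fq=\lz{1,\varpi}$, where the second summand is spanned by $v=\alpha_1-\alpha_2$.

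\subsection{Walls}
We consider sublattices
$$K=I_1\perp\dots\perp I_j\perp X\subset L,\qquad I_i\cong I(m_i),$$
where $X$ is $0$, $A_1(m)$, $A_1^2$ or $A_2$, and the standard basis vectors of all summands are short roots of $L$. Let $v_i\in I_i$ correspond to $v$. Put $U=K^\perp\cap L$, and let $\Lambda(U)\subset\Lambda^n$ be its hyperbolic space. Subscripts $K$ and $U$ denote orthogonal projections.

A \emph{wall} is a hyperplane of $\Lambda(U)$ cut out by a mirror of $L$. The walls divide $\Lambda(U)$ into \emph{cells}. Each cell lies in a chamber, so all cells are compact if $L$ is reflective.

\begin{lemma}\label{walls}
Suppose $X=0$ or $Q(U)\subset\fq$. Then every wall is cut out by a root $r$ of one of the following kinds.
\begin{enumerate}
\item For some $i$, the root $r$ generates a system $H_3$ with $I_i$, and is orthogonal to the other irreducible summands of $K$. Moreover $Q(r_U)=m_i/\varpi$ and $r\cdot v_i\notin\fq$.
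\item $r\in U$.
\item Together with a summand $A_1(m)$ of $X$, the root $r$ spans a copy of $I(m)$ orthogonal to the other irreducible summands of $K$.
\end{enumerate}
\end{lemma}
We say that a wall of the first kind has \emph{color} $i$.
\begin{proof}
A root $r$ that cuts out a wall generates a finite reflection group with the roots of $K$. Let $W_r$ be the irreducible factor containing the reflection in $r$. Its rank is one more than the total rank of the irreducible summands not orthogonal to $r$. If there are no such summands, we are in case (2).

If $I_i$ is one of them, then $W_r$ has type $H_3$ or $H_4$. In type $H_4$ the only other summand involved is spanned by a single root. The roots of $H_4$ orthogonal to it form a system $H_3$ that contains $I_i$ and cuts out the same wall. In $H_3$ all roots are conjugate, so they have norm $m_i$. One of them, which we take as $r$, has projection of norm $m_i/\varpi$ on the fivefold axis. Then $Q(r_K)$ is not integral at $\fq$, so $r\cdot v_i\notin\fq$. This is case (1).

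Otherwise $W_r$ has type $A_3$, $B_3$, $H_3$, or is dihedral of order $2k$ with $k\in\{3,4,5,6,10\}$. For $k=5$ or $10$, the rotation of order $5$ puts us in case (3). In the remaining types, the Cartan determinant is prime to $\fq$, and simple roots can be chosen with norm ratios $1$, $2^{\pm1}$ or $3^{\pm1}$. By Lemma \ref{roots} they span a unimodular sublattice of $L_\fq$. Splitting off the summands of $X$ leaves a vector of unit norm in $U_\fq$, contrary to hypothesis.
\end{proof}

\subsection{Subspaces without walls}
Write $K_\fq=K_0\perp K_1(\varpi)$, where $K_0=\lz{m_1,\dots,m_j}\perp X_\fq$, and $K_1=\lz{m_1,\dots,m_j}$ has basis $v_1,\dots,v_j$. The lattice $\lz{\varpi m}$ embeds in $\HH$ as the span of $(1,\varpi m)$, and its complement is spanned by the primitive vector $(1,-\varpi m)$.

If $E\cong K_0\perp\HH^j\perp Z$, we can embed $K_\fq$ in $L_\fq$ by putting each $v_i$ in its own copy of $\HH$. We call this the \emph{free} embedding. For it,
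\begin{equation}\label{free}
U_\fq=Z\perp K_1(-\varpi)\perp E'(\varpi).
\end{equation}
The next lemma uses a different embedding, in which a relation among the $v_i$ excludes all colored walls.

\begin{lemma}\label{tied}
Suppose one of the following holds, where $m$ is totally positive and prime to $\fq$.
\begin{enumerate}[(i)]
\item $a=0$, $K=I^3\perp I(m)$ and $E\cong K_0\perp\HH^3$.
\item $a=1$, $K=I^3\perp I(m)$ or $I^3\perp A_2$, and $E\cong K_0\perp\HH^{j-1}$.
\item $a=2$, $K=I^4$ and $E\cong K_0\perp\HH^2$.
\end{enumerate}
Suppose also that for every $\fp\neq\fq$ there is an embedding $K_\fp\to L_\fp$ for which the reflections in the basis vectors preserve $L_\fp$. Then $L$ is not reflective.
\end{lemma}
\begin{proof}
Every nonzero element of $\F_5$ is a sum of three nonzero squares. We use this to find a splitting $K_1=C\perp K_2$ and a vector $c=\sum c_iv_i\in C$ with every $c_i$ a unit. In case (i), take $c$ isotropic and $C\cong\HH$. In case (ii), take $c$ to span a lattice $C\cong E'$. In case (iii), take $C\cong E'$ spanned by $c_1v_1+c_2v_2+c_3v_3$ and $v_4$.

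Embed $K_2(\varpi)$ in copies of $\HH$ as above. In case (i), embed $C(\varpi)$ in the remaining $\HH$ with $c\mapsto(\varpi,0)$. In the other cases, identify $C(\varpi)$ with $E'(\varpi)$. Then $c\in L_\fq^\circ$, and $U_\fq\cong K_2(-\varpi)$ is primitive in $E$. Lemma \ref{embed} realizes this embedding globally, with the basis vectors of $K$ mapping to roots.

Now apply Lemma \ref{walls}. There is no wall of color $i$, because $r\cdot c=c_i\,r\cdot v_i$ would be a unit. There is no short root in $U$, because $Q(U)\subset\fq$. There is no long root in $U$, because $U_\fq\cap L_\fq^\circ=\varpi U_\fq$. The third kind needs a summand $A_1(m)$, which $K$ does not have. So $\Lambda(U)$ is a single cell. It is not compact, since $U$ has rank at least $2$.
\end{proof}

\subsection{Right-angled cells}

\begin{lemma}\label{cells}
Suppose that all $m_i=1$, that $U_\fq(\varpi^{-1})$ is unimodular, and that any two long roots have proportional or orthogonal images in $L_\fq^\circ/\varpi L_\fq$. Suppose also that $U$ has rank at least $4$, or that it has rank $3$ and $a=0$. Then no compact cell is bounded only by walls of the first two kinds.
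\end{lemma}
The hypothesis on long roots is automatic when $a\leq1$.
\begin{proof}
The dual lattice $U_\fq^*=\varpi^{-1}U_\fq$ is unimodular for the form $\varpi Q$. Give a colored wall the normal vector $y=r_U$, so that $\varpi Q(y)=1$. A root $r\in U$ is long, and we give its wall the normal vector $y=r/\varpi$. In both cases $y\in U_\fq^*$ and $\varpi Q(y)$ is a unit at $\fq$.

Take two distinct walls, with roots $r,r'$ and normals $y,y'$, and put
$$T=\frac{(y\cdot y')^2}{Q(y)Q(y')}.$$
This is $4\cos^2$ of their angle, or $4\cosh^2$ of their distance. We claim that $T\in\fo$, and that $y,y'$ are orthogonal or proportional in $U_\fq^*/U_\fq$.
\begin{itemize}
\item If the walls have different colors, then $\varpi\,y\cdot y'=\varpi\,r\cdot r'\in\fq$.
\item If both have color $i$, then $\varpi\,y\cdot y'\in\fo$. Since $I^*/I\cong\F_5$, the vectors $r_K$ and $r'_K$ are proportional modulo $I_i$. So $y$ and $y'$ are proportional modulo $U$.
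\item If the first is colored and $r'\in U$, then $\varpi\,y\cdot y'=r\cdot r'\in Q(r')\fo\subset\fq$, and $T=\varpi(r\cdot r')^2/Q(r')$.
\item If $r,r'\in U$, then $T$ is the product of the integers $r\cdot r'/Q(r)$ and $r\cdot r'/Q(r')$. The rest is the hypothesis on long roots.
\end{itemize}
Since $\fq^2=(5)$, the claim gives
\begin{equation}\label{cong}
T\equiv0\text{ or }4\pmod5.
\end{equation}
So $T-\overline T\in5\sqrt5\,\Z$, while $T\geq0$ and $0\leq\overline T<4$. It follows that $T=0$ or $T\geq5\sqrt5$. Thus the cell is right-angled. As $5\sqrt5>4\varphi^2$, Lemma \ref{thin}(ii) rules out dimension $3$ or more.

It remains to treat a polygon with $a=0$. All its sides are colored, so $\varpi Q(y)=1$ and $\varpi\,y\cdot y'\in\fo$ for all normals. Take the adjacent sides given by Lemma \ref{thin}(i), and put $t=2\cosh\ell$ and $u=2\cosh\ell'$. By \eqref{normals}, $t$, $u$ and $w=2\sinh\ell\sinh\ell'$ lie in $\fo$. We have
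$$t,u>2,\qquad|\overline t|,|\overline u|<2,\qquad(t-2)(u-2)<16,\qquad(t^2-4)(u^2-4)=4w^2,$$
and $t^2,u^2$ satisfy \eqref{cong}. Since $2$ is prime in $\fo$, we may assume $u=2\tau$ with $\tau\in\fo$.

The integers with $2<t<4$ and $|\overline t|<2$ are $1+\varphi$, $2\varphi$ and $2+\varphi$. Only the last has a square satisfying \eqref{cong}. So $t\geq2+\varphi$, and hence $\tau<1+8/\varphi<6$. The integers with $1<\tau<6$ and $|\overline\tau|<1$ are
$$\varphi,\quad1+\varphi,\quad1+2\varphi,\quad2+2\varphi,\quad1+3\varphi.$$
Their squares are $1+\varphi$, $2+3\varphi$, $5+8\varphi$, $8+12\varphi$ and $10+15\varphi$, so \eqref{cong} forces $\tau=1+3\varphi$. Then $t<2+16/(6\varphi)<4$, so $t=2+\varphi$. Now $t^2-4$ and $u^2-4$ have field norms $-19$ and $-144$. Their product is not a square, a contradiction.
\end{proof}

\subsection{Proof of Theorem \ref{main}}
Suppose there is a reflective lattice of rank $N\geq10$. By Lemmas \ref{reduce} and \ref{field} we may take it to be normalized over $\Z[\varphi]$. Choose $N\geq10$ as small as possible.

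Suppose $N\geq12$. Then $N-a_\fp\geq6$ for all $\fp$, so $K=I$ embeds in $L$. By Lemma \ref{walls}, the reflection of $U\otimes F$ in a wall is either the reflection in a root lying in $U$, or $x\mapsto x-(x\cdot r)\varpi r_U$. Both preserve $U$. So $U$ is reflective of rank $N-2$, against the choice of $N$. (This is an instance of the Borcherds--Allcock theorem on faces of Coxeter polytopes \cite{Al06}.)

So we are in one of the cases of Lemma \ref{list}. Unless we say otherwise, the embeddings below exist at primes other than $\fq$ by Lemmas \ref{list} and \ref{embed}(iii). We make them global by Lemma \ref{embed}(ii).

\subsubsection*{Case (A)}
Here $E$ has rank $10$. Embed $I^3$ freely, and let $M$ be its complement. Then $M$ has rank $4+a$, and in \eqref{free} the summand $Z$ has rank $1$. There are three possibilities.

First suppose $M$ contains a lattice $I(m)$ spanned by short roots. Then $Z\cong\lz m$. Lemma \ref{tied} applies to $K=I^3\perp I(m)$, with its given embeddings away from $\fq$.

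Next suppose $M$ contains a short root, of norm $m$ say, but no such lattice. Take $K=I^3\perp A_1(m)$. Then $U$ has rank $3+a$, the lattice $U_\fq(\varpi^{-1})$ is unimodular, and there are no walls of the third kind. This contradicts Lemma \ref{cells}.

Finally suppose $M$ contains no short root, and take $K=I^3$. If $a=1$, give the walls of the long roots in $M$ a fourth color. Walls of different colors that meet are orthogonal. Indeed, the irreducible factor containing $I_i$ at a common point has type $H_3$ or $H_4$. It contains no long root, and it has no room for both $H_3$ and a further summand of $K$.

Distinct walls of the same color do not meet. For a color $i\leq3$, their roots would generate $H_4$ with $I_i$, and this contains short roots orthogonal to $K$. For the fourth color, the roots $r,r'$ are proportional in $L_\fq^\circ/\varpi L_\fq$, so their angle has $4\cos^2\theta\equiv4\pmod\fq$. The possible values of $4\cos^2\theta$ are $0,1,2,3,\varphi^{\pm2},\varpi,\overline\varpi$, so it is $\varphi^{\pm2}$. Hence the roots span $I(m)$ with $m=Q(r)$. The vector $v$ of this lattice has norm $\varpi m$, so it vanishes in the anisotropic line $L_\fq^\circ/\varpi L_\fq$. By Lemma \ref{roots}, $v/\varpi$ is then a short root in $M$, which is excluded.

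So a cell is a compact right-angled polytope of dimension $3+a$ with $3+a$ colors, in which adjacent facets have different colors. The sides of each $2$-face then alternate between two colors. This contradicts the existence of a pentagon.

\subsubsection*{Case (B)}
Let $a=1$, so that $E$ has rank $9$. If its discriminant is a nonsquare, apply Lemma \ref{tied}(ii) to $I^3\perp A_2$. If it is a square, embed $K=I^3$ freely. Then $Z=0$ and $U$ has rank $4$, contradicting Lemma \ref{cells}.

Let $a=2$, so that $E$ has rank $8$. If its discriminant is a square, apply Lemma \ref{tied}(iii). Otherwise embed $K=I^2\perp A_2$ freely. Again $Z=0$ and $U$ has rank $4$, and Lemma \ref{cells} applies once we check its hypothesis on long roots.

We have $\det L=5\Delta$, where $\Delta$ has field norm $-11$. So $\Delta^2\equiv-11\pmod\fq$, and $\Delta\equiv\pm2$ is a nonsquare. Hence $E'\cong\lz{1,1}$. Up to squares of units, a long root has $Q(r)/\varpi$ equal to $1$, $3+\varphi$ or $4-\varphi$. All three are $1$ modulo $\fq$. In the plane $x_1^2+x_2^2$ over $\F_5$, the vectors whose norm is a nonzero square lie on the two axes, as required.

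\subsubsection*{Case (C)}
Here $E$ has rank $11$. If its discriminant is a nonsquare, embed $K=I^3\perp A_2$ freely. Then $Z=0$ and $U$ has rank $3$, contradicting Lemma \ref{cells}.

Suppose the discriminant is a square. If $a_{(2)}=2$, then $\det L$ is $8$ times a unit, and the signatures force that unit to be $-\varphi$ times a square. The discriminant $\det L/2^{11}$ would then be a nonsquare. So $a_\fp\leq1$ for every $\fp$.

It follows that $H_4\perp I^2\perp A_1$ embeds in $L$. At $(2)$, embed $H_4\perp I^2$ first; its complement contains a unimodular plane, which represents $1$. At $\fq$, use $E\cong H_4\perp\lz{1,1,1}\perp\HH^2$ and embed $I^2$ freely. Choosing $I\perp A_1$ inside $H_4$, we obtain $K=I^3\perp A_1^2\subset L$. The complement of $I\perp A_1$ in $H_4$ is $\lz\varpi$ at $\fq$, so $U_\fq(\varpi^{-1})$ is unimodular of rank $3$. The vectors $v_1,v_2,v_3$ are independent modulo $\fq L$, and $H_4$ provides a colored wall.

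We claim that any other wall meeting a colored wall is colored. There are no walls of the second kind. So let the first wall come from a system $H_3\supset I_1$, after renumbering, and let the second come from a lattice $I_4\cong I$ containing one summand $A_1$. If $H_3$ and $I_4$ were in the same irreducible factor at the common point, that factor would be an $H_4$ in the span of $I_1\perp I_4$. The walls would then coincide. Therefore
$$H_3\perp I_2\perp I_3\perp I_4\perp A_1\subset L.$$
At $\fq$ this lattice has a unimodular summand of rank $7$. Its complement in $L/\fq L$ is nondegenerate of dimension $4$, and contains the orthogonal isotropic vectors $v_2,v_3,v_4$. So there is a nontrivial relation $c_2v_2+c_3v_3+c_4v_4\in\fq L$, necessarily with $c_4\not\equiv0$. Taking norms gives $c_2^2+c_3^2+c_4^2\equiv0\pmod\fq$. So exactly one of $c_2,c_3$ is nonzero, say $c_2$.

Thus $L$ contains an integral overlattice of $I_2\perp I_4$ of index $5$. There are two of these, exchanged by negating $I_4$. Both are copies of $H_4$, because $H_4$ contains $I\perp I$ with index $5$. So the second wall has color $2$, proving the claim.

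Take a cell with a side on a colored wall. By the claim all its sides are colored, which contradicts Lemma \ref{cells}. This finishes the proof of Theorem \ref{main}.\qed

\subsection{Proof of Theorem \ref{root2}}\label{last}
Now let $\fo=\Z[\sqrt2]$, $\fp=(\sqrt2)$ and $\varpi=2+\sqrt2$. By Lemmas \ref{reduce}, \ref{field} and \ref{list2}, it suffices to treat a normalized lattice $L$ of rank $9$ with no bad odd prime. Put $a=a_\fp\leq4$ and $k=\lfloor a/2\rfloor$. We will find two central symmetries of one chamber. Nikulin \cite{Ni00} used such symmetries in rank $3$.

We need the rootless unimodular lattice of rank $8$, a form of the Barnes--Wall lattice \cite{HH,NRS}. Let $B_1\subset\Z^8$ consist of the vectors whose coordinates have equal parity and sum divisible by $4$. Let $B_2\subset\Z^8$ be the preimage of the extended Hamming code. They have indices $2^8$ and $2^4$, and squared lengths in $8\Z$ and $4\Z$ respectively. They pair evenly with each other, and $2B_2\subset B_1\subset B_2$. So
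$$B=B_1+\sqrt2B_2,\qquad Q(z)=|z|^2/(4\varpi),$$
is an integral $\fo$-lattice. The indices show that it is unimodular. Its determinant is a totally positive unit, hence a square, so $B_\fp\cong\HH^4$.

If $z=z_1+\sqrt2z_2$ has norm $1$ or $2-\sqrt2$, then $|z_1|^2+2|z_2|^2=8$. So $z_1=0$ or $z_2=0$, and $|z|^2=8$. Thus $B$ has no vector of norm $1$. Its vectors of norm $2-\sqrt2=\varpi(\sqrt2-1)^2$ lie in at most $15+15$ classes of $B/\fp B$, all nonzero.

The orthogonal group of $B/\fp B$ is transitive on the $135$ nonzero isotropic vectors, and $3\cdot30<135$. So some totally isotropic plane $S\subset B/\fp B$ avoids these classes. Choose a hyperbolic basis $e_1,f_1,\dots,e_4,f_4$ of $B_\fp$ such that $e_1,e_2$ span $S$. Let $K\subset B$ be the sublattice obtained at $\fp$ by replacing $f_i$ with $\varpi f_i$ for $i\leq k$.

Put $c=\det L/(2\varpi^{2k})$. We claim that $L\cong K\perp\fo x$ with $Q(x)=c$. The two lattices have the same determinant and signatures, and are unimodular at odd primes. By Hilbert reciprocity they span isometric spaces, so $V_\fp$ is split. In \eqref{jordan} we can choose $E$ split if $a$ is even, and $E'$ split if $a$ is odd. The other one is then split too, since otherwise $V_\fp$ would have an anisotropic kernel of dimension $3$. So $L_\fp\cong\HH^{4-k}\perp\HH(\varpi)^k\perp\lz c$, and Lemma \ref{embed}(i) proves the claim.

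By Lemma \ref{roots}, up to units a root of $L$ has norm $1$, or has norm $\varpi$ and lies in $L_\fp^\circ$. The image of $K\cap L_\fp^\circ$ in $B/\fp B$ lies in $S$. So no root is orthogonal to $x$. The reflection in the time-like vector $x$ preserves $L$.

We now construct a second such vector. Write $e,f$ for $e_{k+1},f_{k+1}$. Put $\lambda=\varpi^{a-2k}$ and $\eta=2c/\lambda$, so that $\eta$ is twice a unit. The vector $x+\lambda f$ has norm $c$, and its reflection preserves $L_\fp$ by Lemma \ref{roots}. Its complement in the span of $e,f,x$ has basis $f,\ \eta e-x$. Define an isometry $\psi$ of $V_\fp$ by fixing the other $e_i,f_i$ and sending
$$x+\lambda f\mapsto x,\qquad f\mapsto\eta f,\qquad\eta e-x\mapsto e+cf.$$
Let $\widetilde L$ agree with $\psi(L_\fp)$ at $\fp$ and with $L$ elsewhere.

The reflection in $x$ preserves $\widetilde L$, and $\widetilde K=x^\perp\cap\widetilde L$ is a proper sublattice of $K$. The image of $\widetilde K\cap\widetilde L_\fp^\circ$ in $B/\fp B$ lies in the span of $e_1,\dots,e_{\lceil a/2\rceil}$, hence in $S$. So no root of $\widetilde L$ is orthogonal to $x$. By Lemma \ref{embed}(i), $\widetilde L\cong L$.

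We thus have two points of $\Lambda^8$ that lie on no mirror of $L$, and whose central symmetries belong to $\Aut(L)$. They are inequivalent under $\Aut(L)$, because $K$ and $\widetilde K$ have different determinant ideals. Move them by $W$ into one chamber. Both symmetries preserve that chamber, and their product is a nontrivial translation. So the chamber is not compact, and $L$ is not reflective.\qed

\begin{thebibliography}{99}

\bibitem{Al06} D. Allcock, \emph{Infinitely many hyperbolic Coxeter groups through dimension 19}, Geom. Topol. 10 (2006), 737--758.

\bibitem{Al12} D. Allcock, \emph{The reflective Lorentzian lattices of rank 3}, Mem. Amer. Math. Soc. 220 (2012), no. 1033.

\bibitem{Be11} M. Belolipetsky, \emph{Finiteness theorems for congruence reflection groups}, Transform. Groups 16 (2011), 939--954.

\bibitem{Be16} M. Belolipetsky, \emph{Arithmetic hyperbolic reflection groups}, Bull. Amer. Math. Soc. 53 (2016), 437--475.

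\bibitem{BR} M. Borovoi and Z. Rudnick, \emph{Hardy--Littlewood varieties and semisimple groups}, Invent. Math. 119 (1995), 37--66.

\bibitem{BT} F. Bruhat and J. Tits, \emph{Sch\'emas en groupes et immeubles des groupes classiques sur un corps local, II}, Bull. Soc. Math. France 115 (1987), 141--195.

\bibitem{Bu84} V. O. Bugaenko, \emph{Groups of automorphisms of unimodular hyperbolic quadratic forms over the ring $\Z[(\sqrt5+1)/2]$}, Moscow Univ. Math. Bull. 39 (1984), 6--14.

\bibitem{Bu90} V. O. Bugaenko, \emph{On reflective unimodular hyperbolic quadratic forms}, Selecta Math. Soviet. 9 (1990), 263--271.

\bibitem{Bu92} V. O. Bugaenko, \emph{Arithmetic crystallographic groups generated by reflections, and reflective hyperbolic lattices}, Adv. Soviet Math. 8 (1992), 33--55.

\bibitem{Es} F. Esselmann, \emph{\"Uber die maximale Dimension von Lorentz-Gittern mit coendlicher Spiegelungsgruppe}, J. Number Theory 61 (1996), 103--144.

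\bibitem{HH} J. S. Hsia and D. C. Hung, \emph{Even unimodular 8-dimensional quadratic forms over $\Q(\sqrt2)$}, Math. Ann. 283 (1989), 367--374.

\bibitem{Ko} A. Kolpakov, \emph{Linear programming certificates for dimension bounds of hyperbolic Coxeter polytopes}, arXiv:2611.31913.

\bibitem{Ma} S. Ma, \emph{Finiteness of 2-reflective lattices of signature $(2,n)$}, Amer. J. Math. 139 (2017), 513--524.

\bibitem{Mark} A. Mark, \emph{The classification of rank 3 reflective hyperbolic lattices over $\Z[\sqrt2]$}, Math. Proc. Cambridge Philos. Soc. 164 (2018), 221--257; arXiv:1512.01133.

\bibitem{Mc} J. Mcleod, \emph{Reflective hyperbolic lattices of rank 3 over $\Z[\varphi]$ and $\Z[\frac{1+\sqrt{13}}2]$}, arXiv:2612.03632.

\bibitem{NRS} G. Nebe, E. M. Rains and N. J. A. Sloane, \emph{The invariants of the Clifford groups}, Des. Codes Cryptogr. 24 (2001), 99--121.

\bibitem{Ni00} V. V. Nikulin, \emph{On the classification of hyperbolic root systems of rank three}, Proc. Steklov Inst. Math. 230 (2000).

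\bibitem{OM} O. T. O'Meara, \emph{Introduction to quadratic forms}, Springer, 1963.

\bibitem{R3} \emph{Reflective hyperbolic lattices of rank 3 over $\Z[\sqrt3]$: Mark's method without a unit of norm $-1$}, arXiv:2612.11508.

\bibitem{Si} C. L. Siegel, \emph{Indefinite quadratische Formen und Funktionentheorie I, II}, Math. Ann. 124 (1951/52), 17--54, 364--387.

\bibitem{Vi67} E. B. Vinberg, \emph{Discrete groups generated by reflections in Lobachevskii spaces}, Mat. Sb. 72 (1967), 471--488.

\bibitem{Vi84} E. B. Vinberg, \emph{Absence of crystallographic groups of reflections in Lobachevskii spaces of large dimension}, Trudy Moskov. Mat. Obshch. 47 (1984), 68--102.

\bibitem{Vo} J. Voight, \emph{Enumeration of totally real number fields of bounded root discriminant}, Lecture Notes in Comput. Sci. 5011, Springer, 2008, 268--281.

\bibitem{We} A. Weil, \emph{Adeles and algebraic groups}, Progr. Math. 23, Birkh\"auser, 1982.

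\end{thebibliography}

\end{document}
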